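\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fP}{\mathfrak P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\op}{\oplus}
\newcommand{\oi}{\ominus}
\newcommand{\hf}{\tfrac12}
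\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}

\title[Symmetry breaking and cohomology of period domains]
{Symmetry breaking operators and the restriction of Dolbeault cohomology of period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ and $\pi'$ be discrete series, or arbitrary limits of discrete series, of $U(p,q)$ and $U(p-1,q)$. We show that every non-zero symmetry breaking operator $\pi\to\pi'$ induces a non-zero restriction map in the Dolbeault cohomology attached to a pair of period domains. The Hodge numbers are read off from the Gan--Gross--Prasad interleaving pattern.

For the coherent pairs of Harris, Kobayashi and Speh the domains are hermitian symmetric, and their conjecture follows with no condition on the distance to the walls. For the remaining pairs we show that domains with fewer Hodge types cannot detect the operator, whatever the coefficients.
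\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be a hermitian space of dimension $n+1$ and signature $(p,q)$, and let $V'$ be the orthogonal complement of a positive vector. Put $G=U(V)$ and $G'=U(V')$. Given discrete series $\pi$ of $G$ and $\pi'$ of $G'$, merge their Harish-Chandra parameters in decreasing order. This gives a word in the letters $+,-$ (for $\pi$) and $\op,\oi$ (for $\pi'$), the \emph{signature} of the pair. By He's theorem \cite{He}, a non-zero symmetry breaking operator $S\colon\pi\to\pi'$ exists exactly when the signature is a Gan--Gross--Prasad (GGP) pattern.

Harris, Kobayashi and Speh \cite{HKS}, continuing \cite{H14}, ask when $S$ can be seen in the coherent cohomology of Shimura varieties. Among the $\binom{2n+1}{n}$ GGP patterns of length $2n+1$ they single out $2^n$ \emph{coherent} ones. They conjecture that for a coherent pair far from the walls, $S$ induces an isomorphism in $(\fP,K)$-cohomology with suitable coefficients \cite[Conjecture 6.3]{HKS}. They prove this for pairs at distance one from an elementary pair \cite[Theorem 6.13]{HKS}. For the other patterns they leave open what geometric meaning $S$ has.

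This article treats all the patterns. Draw the signature as a path which starts at height $0$, goes up at $+$ and $-$, and goes down at $\op$ and $\oi$. The \emph{level} of a letter is the lower of the two heights that it joins. The GGP condition then says that the letters of level $k$ have sign $(-1)^k$, which is the sign rule of a polarized Hodge structure. The levels therefore determine a pair of period domains
\[
D'=G'/L'\ \subset\ D=G/L .
\]
They also determine parabolic subalgebras $\fq'\subset\fq$, irreducible representations $W'$ of $L'$ and $W$ of $L$, and a degree $d$; see Section~\ref{ss:domain}. Let $\cW'$ and $\cW$ be the associated holomorphic bundles. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\pi$ and $\pi'$ be discrete series or limits of discrete series of $G$ and $G'$, degenerate limits included. Let $S$ be a non-zero element of $\Hom_{\fg',K'}(\pi,\pi')$. Then the signature is a GGP pattern, and the following hold.
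\begin{enumerate}
\item Up to a scalar, there is a unique non-zero $G'$-equivariant holomorphic differential operator $\cD$ from $\cW^\vee$ on $D$ to $\cW'^\vee$ on $D'$.
\item The map induced by $S$ and $\cD$,
\begin{equation}\label{eq:main}
H^d(\fq,L;\pi\otimes W^\vee)\longrightarrow H^d(\fq',L';\pi'\otimes W'^\vee),
\end{equation}
is not zero.
\item If $\pi$ and $\pi'$ are discrete series, then \eqref{eq:main} is an isomorphism of lines, and both cohomologies vanish in all other degrees.
\end{enumerate}
\end{theorem}

A continuous operator restricts to an element of $\Hom_{\fg',K'}(\pi,\pi')$, so the theorem applies to it. A pair is coherent exactly when only the levels $0$ and $-1$ occur. In that case $(\fq,L)=(\fP,K)$, and we deduce the conjecture of \cite{HKS} for all coherent pairs (Corollary~\ref{cor:HKS}).

Our second result (Theorem~\ref{thm:optimal}) shows that the passage to period domains is forced. A flag domain with compact isotropy can detect $S$, with any finite-dimensional coefficients, only if it has at least as many Hodge types as $D$. In particular, $(\fP,K)$-cohomology detects the coherent pairs and no others.

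Finally, on compact quotients the GGP period is non-zero if and only if the corresponding restriction map in Dolbeault cohomology is non-zero (Corollary~\ref{cor:global}). We make no rationality statement for it. When three or more levels occur the domain is non-classical, and such quotients are not algebraic \cite{GRT}.

The method of \cite{HKS} is to translate a pair to one whose minimal $K$-types match. In the pattern $+-+\op\oi$, for instance, there is no such pair. We argue instead by induction on $n$. A peak or a valley of the path is removed by taking cohomology for the nilradical of a maximal parabolic subalgebra. Two long exact sequences (Proposition~\ref{prop:cross}) show that $S$ survives this operation. The induction produces maps of Harish-Chandra modules that are not known beforehand to be continuous. We therefore prove along the way the branching law for Harish-Chandra modules, including all higher $\Ext$ groups (Theorem~\ref{thm:ext}).

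Several ingredients come from earlier work. The translation of symmetry breaking operators by the standard representation is due to \cite[Section 5]{HKS}. The stability of multiplicities inside fences is due to Kobayashi and Speh \cite{KS}. Lemma~\ref{lem:move} extends these results to $\Ext$ groups. Translation was also used by Sun \cite{Sun} to prove non-vanishing in $(\fg,K)$-cohomology. Januszewski \cite[Theorem G]{J} proved multiplicity one for the Harish-Chandra modules of discrete series under an additional interlacing condition, by a different method. The use of non-classical domains for degenerate limits goes back to Carayol \cite{Ca}. Lee \cite[Theorem 1.3]{Le} constructed a non-zero restriction map for the totally degenerate limits of $SU(2,1)\supset SU(1,1)$, and asked about the global analogue in higher rank. Section~\ref{sec:ex} gives the local map for unitary groups of every rank.

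\medskip
\emph{An outline of the article.} Part 1 fixes the parameters, constructs the period domains, and computes the $\fu$-cohomology of discrete series. Part 2 studies translations inside and across fences, and proves Theorem~\ref{thm:main} and its converse. Part 3 contains the global statement and examples.

\part{Local theory}

\section{Conventions and parameters}

\subsection{Unitary Groups and Subgroups}
Fix an orthogonal basis $f_0,\dots,f_n$ of $V$ with $f_0$ positive and $V'=f_0^\perp$. Let $V^\pm$ be the spans of the positive and the negative basis vectors, and put $K=U(V^+)\times U(V^-)$. Gothic letters denote complexified Lie algebras, $\fg=\fk\oplus\fp$, and $E_{ab}$ are the matrix units. A prime on a subgroup or subalgebra denotes its intersection with $G'$ or $\fg'$. All parabolic subalgebras contain the diagonal Cartan subalgebra. As in \cite{HKS}, $\fP=\fk\oplus\Hom(V^-,V^+)$. Representations of $G$ and $G'$ are identified with their Harish-Chandra modules.

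The groups $\Ext_{\mathfrak h,H}$ are computed by relative Lie algebra cochains, and we allow bounded complexes as arguments. We compose $\Ext$ classes with homomorphisms, and restriction of a class to $\fg'$ is not shown in the notation. We use Shapiro's lemma, the Hochschild--Serre spectral sequence and Wigner's lemma as in \cite{KV}. Put
\[
\cE^m(\pi,\pi')=\Ext^m_{\fg',K'}(\pi,\pi').
\]

\subsection{Parameters and Levels}
A \emph{parameter} for $G$ is a weakly decreasing sequence $\lambda$ of $n+1$ entries in $\Z+\frac n2$, each with a sign, $p$ of the signs being plus. Placing each entry on a basis vector of its sign gives a weight, and the order of the entries gives a positive system. Let $\pi(\lambda)$ be the corresponding limit of discrete series \cite{KZ}. It is zero if two neighbouring equal entries have the same sign, and irreducible otherwise. It is a discrete series if $\lambda$ is regular.

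Parameters $\lambda'$ for $G'$ are defined in the same way, with entries in $\Z+\frac{n-1}2$. Throughout, $\pi=\pi(\lambda)$ and $\pi'=\pi(\lambda')$. The pair is \emph{regular} if both parameters are regular. We identify entries with the letters of the signature, and we say that two letters are \emph{of the same kind} if they come from the same parameter.

The signature is a \emph{GGP pattern} if adjacent letters of the same kind have opposite signs, and adjacent letters of different kinds have equal signs. It is \emph{coherent} if it consists of blocks $+\op$ and $\oi-$ followed by a final $+$. See \cite[Definition 3.3 and Proposition 4.3]{HKS}. The path and the levels were defined in the introduction; the path ends at height $1$.

\begin{lemma}
A signature is a GGP pattern if and only if it obeys the \emph{sign rule}: each letter of level $k$ has sign $(-1)^k$. A GGP pattern is coherent if and only if all its levels lie in $\{-1,0\}$.
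\end{lemma}

\begin{proof}
The levels of adjacent letters differ by one if the letters are of the same kind, and are equal otherwise. So the GGP condition says that $(-1)^k$ times the sign is constant. The parameters $\lambda$ and $\lambda'$ have equally many entries of each level $k\ne0$, and $\lambda$ has one more of level $0$. Since $\lambda$ has one more plus sign than $\lambda'$, the constant is $+1$. The second assertion is clear from the path.
\end{proof}

\subsection{The Period Domain of a GGP Pattern}\label{ss:domain}
Let the signature be a GGP pattern, and let $n_k$ be the number of entries of $\lambda$ of level $k$. Choose a decomposition $V=\bigoplus_kV_k$, where $V_k$ is spanned by $n_k$ basis vectors of sign $(-1)^k$ and $f_0\in V_0$. Put
\[
L=\prod_kU(V_k),\qquad \fu=\bigoplus_{k>l}\Hom(V_l,V_k),\qquad \fq=\fl\oplus\fu .
\]
Then $D=G/L$ is the domain of polarized complex Hodge structures on $V$ with Hodge numbers $n_k$. We take $\fu$ as its antiholomorphic tangent space.

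The entries of $\lambda$ of a given level are distinct. Place those of level $k$ on the basis of $V_k$, and call the resulting weight $\xi$. Let $W$ be the irreducible representation of $L$ with Harish-Chandra parameter $\xi-\rho(\fu)$. Define $W'$ from $\lambda'$, $L'$ and $\fu'$ in the same way.

Let $d$ be the number of pairs $(x,x')$ of entries of $\lambda$ such that $x$ has higher level than $x'$, and either
\begin{itemize}
\item the signs are opposite and $x$ precedes $x'$, or
\item the signs are equal and $x'$ precedes $x$.
\end{itemize}
For a coherent pair, $W$ and $d$ are the coherent parameter $W_\pi$ and the degree $q(\pi)$ of \cite{HKS}.

Put $N=U(\fg)\otimes_{U(\fq)}W$ and $N'=U(\fg')\otimes_{U(\fq')}W'$. Then
\[
H^*(\fq,L;\pi\otimes W^\vee)=\Ext^*_{\fg,L}(N,\pi)=\Hom_L(W,H^*(\fu,\pi)).
\]
By the duality theorem of Kobayashi and Pevzner \cite{KP}, the differential operators in Theorem~\ref{thm:main} are the elements $\cD$ of $\Hom_{\fg'}(N',N)$. The map \eqref{eq:main} is
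\[
\Ext^d_{\fg,L}(N,\pi)\longrightarrow\Ext^d_{\fg',L'}(N',\pi'),\qquad c\longmapsto S\circ c\circ\cD .
\]

\section{Preliminaries: $\fu$-cohomology of discrete series}

In this section all parameters are regular.

\subsection{A Formula of Kostant Type}
For a Borel subalgebra the next proposition is Schmid's theorem \cite{Sch}. The general case is probably known to experts, and we include a proof.

\begin{proposition}\label{prop:kostant}
Let $G$ be a product of unitary groups, and let $\pi$ be a discrete series with Harish-Chandra parameter $\lambda$. Let $\fq=\fl\oplus\fu$ be any parabolic subalgebra containing the diagonal Cartan subalgebra, and put $M=K\cap L$. Then $H^*(\fu,\pi)$ is the direct sum, over $\xi\in W_K\lambda$ modulo $W_M$, of the discrete series of $L$ with parameter $\xi-\rho(\fu)$. The summand for $\xi$ lies in degree
\[
d_\fu(\xi)=\#\{\alpha\in\Delta(\fu\cap\fk):\langle\alpha,\xi\rangle<0\}+\#J_\xi,
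\]
where $J_\xi=\{\alpha\in\Delta(\fu\cap\fp):\langle\alpha,\xi\rangle>0\}$.
\end{proposition}

\begin{proof}
Fix positive roots for $\fm$, extend them to $\fk$ by $\Delta(\fu\cap\fk)$, and let $\rho_\fm$, $\rho_c$ be the half-sums. Take each $\xi$ dominant for $\fm$. Let $\rho_n(\xi)$ be the half-sum of the noncompact roots positive on $\xi$, and $\rho_\fl(\xi)$ that of the roots of $\fl$ positive on $\xi$.

There is an $M$-equivariant spectral sequence from $H^*(\fu\cap\fk,\pi)\otimes\bigwedge^*(\fu\cap\fp)^*$ to $H^*(\fu,\pi)$. By the description of the $K$-types of $\pi$ and Kostant's theorem, each $M$-type in the initial term has highest weight
\[
\nu=\xi+\rho_n(\xi)-\rho_c+Q-\textstyle\sum J .
\]
Here $Q$ is a sum of noncompact roots positive on $\xi$, and $J\subset\Delta(\fu\cap\fp)$. Equivalently,
\[
\nu+2\rho_\fm+\rho(\fu)=\xi+\rho_\fl(\xi)+Q',\qquad Q'=Q+\textstyle\sum J_\xi-\sum J .
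\]
The weight $Q'$ is a sum of roots positive on $\xi$. It vanishes only if $Q=0$ and $J=J_\xi$; call the weight $\nu$ in this case $\nu_\xi$.

Let $\mathcal Z$ be the set of all sums $\sum t_\alpha\alpha$ over the positive roots of $\fl$, with $|t_\alpha|\le\frac12$. For $z\in\mathcal Z$ we have $\langle\rho_\fl(\xi)-z,\xi\rangle\ge0$. Hence
\begin{equation}\label{eq:norm}
|\nu+2\rho_\fm+\rho(\fu)-z|\ge|\lambda|,
\end{equation}
with equality only if $Q'=0$ and $z=\rho_\fl(\xi)$.

It follows that $\nu_\xi$ occurs at most once in the initial term. It does occur, in degree $d_\fu(\xi)$. Indeed, $-\sum J_\xi$ is a lowest weight in $\bigwedge^*(\fu\cap\fp)^*$, and the sum of a highest and a lowest weight occurs in a tensor product whenever it is dominant. So $\nu_\xi$ occurs exactly once in $H^*(\fu,\pi)$.

Let $Z$ be an irreducible subquotient of $H^*(\fu,\pi)$, with lowest $M$-type $\nu$. By the Casselman--Osborne theorem, its infinitesimal character plus $\rho(\fu)$ is real and has norm $|\lambda|$. We now use Vogan's classification \cite[Proposition 5.3.3 and Section 6.5]{V}. It gives $z\in\mathcal Z$ such that $\nu+2\rho_\fm-z$ is the compact part of the infinitesimal character of $Z$. If this weight is regular, then $Z$ is the discrete series with that parameter. Thus equality holds in \eqref{eq:norm}. So $\nu=\nu_\xi$, and $Z$ is the discrete series with parameter $\xi-\rho(\fu)$.

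These modules occur once each and have distinct infinitesimal characters, so their sum is direct.
\end{proof}

\subsection{Maximal Parabolic Subalgebras}
Choose a basis vector in $V'$, renumber it $f_1$, and let $\epsilon$ be its sign. Put
\[
\fn=\bigoplus_{b\ne1}\C E_{1b},\qquad\bar\fn=\bigoplus_{b\ne1}\C E_{b1}.
\]
These are the nilradicals of parabolic subalgebras $\fr$ and $\bar\fr$ with Levi subgroup $U(1)\times G_1$, where $G_1=U(f_1^\perp)$. Put $K_1=K\cap G_1$ and $M_1=U(1)\times K_1$. Let $\chi$ be the standard character of $U(1)$. A subscript $t$ denotes the $t$-eigenspace of $E_{11}$.

For an entry $x$ of $\lambda$, let $a(x)$ be the number of earlier entries of the same sign plus the number of later entries of the opposite sign. Define $a'(y)$ likewise for $\lambda'$. Proposition~\ref{prop:kostant} gives
\begin{equation}\label{eq:max}
\begin{aligned}
H^*(\fn,\pi)&=\textstyle\bigoplus_x\chi^{x-n/2}\boxtimes\pi((\lambda\setminus x)+\hf)&&\text{in degree }a(x),\\
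H^*(\bar\fn,\pi)&=\textstyle\bigoplus_x\chi^{x+n/2}\boxtimes\pi((\lambda\setminus x)-\hf)&&\text{in degree }n-a(x),
\end{aligned}
\end{equation}
where $x$ runs over the entries of sign $\epsilon$. The same formulas hold for $\pi'$, with $n-1$ in place of $n$.

If the largest entry of a parameter has sign $\epsilon$, the discrete series is cohomologically induced in the good range from the corresponding summand. Frobenius reciprocity \cite[Theorem 5.120]{KV} and the vanishing theorem in the good range then give the following isomorphisms, natural in $X$.

If $x$ is the largest entry of $\lambda$, let $Z$ be its summand in $H^*(\bar\fn,\pi)$. For every $(\fg,K)$-module $X$,
\begin{equation}\label{eq:F1}
\Ext^m_{\fg,K}(\pi,X)\simeq\Ext^{m+n-a(x)}_{\bar\fr,M_1}(Z,X).
\end{equation}

If $y$ is the largest entry of $\lambda'$, let $\chi^t\boxtimes\pi_1'$ be its summand in $H^*(\fn',\pi')$, so that $t=y-\frac{n-1}2$. For every $(\fg',K')$-module $X$,
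\begin{equation}\label{eq:F2}
\Ext^m_{\fg',K'}(X,\pi')\simeq\Ext^{m-a'(y)}_{\fg_1',K_1'}\bigl(C^*(\fn',X)_t,\pi_1'\bigr).
\end{equation}
Here $C^*$ is the cochain complex, and we have used Poincar\'e duality for $\fn'$.

\subsection{Reduction at a Turn}
\begin{definition}
A \emph{turn} is a pair of adjacent letters, $x$ from $\lambda$ and $y$ from $\lambda'$. It is a \emph{peak} if $x>y$ and a \emph{valley} if $x<y$. It is \emph{tight} if $|x-y|=\frac12$.
\end{definition}

Let $A$ be a tight turn whose two letters have sign $\epsilon$. Put $\fr_A=\fr$ and $\fn_A=\fn$ for a peak, and $\fr_A=\bar\fr$ and $\fn_A=\bar\fn$ for a valley. By \eqref{eq:max}, the entries $x$ and $y$ give summands
\[
\chi^t\boxtimes\pi_A\subset H^*(\fn_A,\pi),\qquad\chi^t\boxtimes\pi_A'\subset H^*(\fn_A',\pi')
\]
with the same $t$. The signature of $(\pi_A,\pi'_A)$ is obtained by deleting $A$, and the other letters keep their levels. Let $e(A)$ be the degree of the first summand minus the degree of the second.

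\begin{lemma}\label{lem:degree}
If the letters of $A$ and all earlier letters obey the sign rule, then $e(A)=0$.
\end{lemma}

\begin{proof}
The number $a(x)$ is the number of entries of sign $-\epsilon$, plus $\epsilon$ times the sum of the signs of the earlier entries. Let $h$ be the height just before $A$. By the sign rule, the sums of earlier signs for $\lambda$ and $\lambda'$ differ by $0$ if $h$ is even, and by $1$ if $h$ is odd. Writing $[\,\cdot\,]$ for the indicator of a condition, we get
\[
a(x)-a'(y)=[\epsilon=-1]+\epsilon\,[h\text{ odd}].
\]
For a peak, $\epsilon=(-1)^h$ and this is $0$. For a valley, $\epsilon=-(-1)^h$ and this is $1$, so that $n-a(x)=n-1-a'(y)$.
\end{proof}

When $e(A)=0$, restriction of cochains followed by $S$ defines an element
\[
S_A\in\Hom_{\fg_1',K_1'}(\pi_A,\pi_A').
\]

\begin{lemma}\label{lem:commute}
Let the signature be a GGP pattern.
\begin{enumerate}
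\item Let $A_1,\dots,A_r$ be tight turns, all peaks or all valleys. Let $U\subset V'$ be spanned by $r$ basis vectors with their signs. Put $\fu_1=\Hom(U^\perp,U)$ for peaks and $\fu_1=\Hom(U,U^\perp)$ for valleys. The entries of the $A_i$ give summands
\[
\tau\boxtimes\pi_1\subset H^*(\fu_1,\pi),\qquad\tau\boxtimes\pi_1'\subset H^*(\fu_1',\pi')
\]
in the same degree. The map between them induced by $S$ is $\mathrm{id}_\tau\otimes S_1$, and $S_1\ne0$ if and only if $(\cdots(S_{A_1})_{A_2}\cdots)_{A_r}\ne0$.
\item If $A$ and $B$ are disjoint tight turns, then $(S_A)_B\ne0$ if and only if $(S_B)_A\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fq_2\subset\fq_1$ be parabolic subalgebras, with nilradicals $\fu_2=\fu_1\oplus\fv$. Consider the spectral sequence from $H^*(\fv,H^*(\fu_1,\pi))$ to $H^*(\fu_2,\pi)$. By Proposition~\ref{prop:kostant}, each infinitesimal character occurs in it in a single bidegree. The same is true for $\pi'$, and the spectral sequence is natural. So, between summands of equal bidegree, the map induced by $S$ on $\fu_2$-cohomology may be computed in two stages.

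For (1), let $\fu_2$ be the sum of the nilradicals used in the successive removals. Then $\fv$ is the nilradical of a Borel subalgebra of $\mathfrak{gl}(U)$. The $\fu_2$-degrees agree by Lemma~\ref{lem:degree}. The two factors for $U$ are the same discrete series $\tau$, because the turns are tight. Hence the $\fv$-degrees agree, and so do the $\fu_1$-degrees. By Schur's lemma the map has the form $\mathrm{id}_\tau\otimes S_1$. On $\fv$-cohomology it induces $S_1$, which is therefore the iterated map.

For two peaks or two valleys, (2) follows from (1). For a peak and a valley, both orders of removal give the same $\fu_2$, and so the same map.
\end{proof}

\part{Translation Functors and Restriction of Cohomology}

\section{Symmetry Breaking under Translation}

\subsection{Translation inside a Fence}
A \emph{move} changes by $\pm1$ an entry that occurs only once in its parameter, without passing an entry of the other parameter. A move does not change the signature. We need two elementary facts.

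First, two regular pairs with the same signature are joined by moves through regular pairs. To see this, raise both to their entrywise maximum, working from left to right.

Second, every pair is reached from a regular pair by moves that lower an entry. Indeed, take the largest repeated value. From left to right, raise by one all letters up to and including the first letter with this value. Read backwards these are lowering moves, and the number of repetitions has dropped.

Let $H$ be one of $K$, $L$, $M_1$. Let $X$ be a $(\fg,H)$-module with infinitesimal character $\lambda$, and $Y$ a $(\fg',H')$-module with infinitesimal character $\lambda'$.

For a move $\lambda\to\lambda+e_i$, let $\psi X$ be the $(\lambda+e_i)$-primary component of $X\otimes V$, with projection $\pr$. Define
\[
\eta_b\colon X\to\psi X,\quad v\mapsto\pr(v\otimes f_b),\qquad\qquad\eta^*=1\otimes f_0^*\colon\psi X\to X .
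\]
The maps $\eta_0$ and $\eta^*$ commute with $\fg'$. For a move $\lambda\to\lambda-e_i$, use $V^*$ in place of $V$. For a move $\lambda'\to\lambda'-e_j$, let $\psi'Y$ be the corresponding component of $Y\otimes V'^*$, and put
\[
\gamma\colon X\to X\otimes V',\qquad v\mapsto\textstyle\sum_{b\ge1}E_{0b}v\otimes f_b .
\]
The functors $\psi$ and $\psi'$ send $\pi$ and $\pi'$ to the limits of discrete series with the moved parameters \cite{KZ}, \cite[Chapter VII]{KV}.

\begin{lemma}\label{lem:move}
Let $\cF$ be $\Ext^m_{\fg',H'}(\,\cdot\,,Y)$ or $\Hom_{\fg'}(Y,\,\cdot\,)$.
\begin{enumerate}
\item For a move of $\lambda$, the maps $\cF(\eta_0)$ and $\cF(\eta^*)$ are bijective.
\item For a lowering move of $\lambda'$, the map $\gamma$ induces, by adjunction, bijections
\[
\Ext^m_{\fg',H'}(X,\psi'Y)\to\Ext^m_{\fg',H'}(X,Y),\qquad\Hom_{\fg'}(Y,X)\to\Hom_{\fg'}(\psi'Y,X).
\]
\end{enumerate}
\end{lemma}

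\begin{proof}
The case of $V^*$ in (1) is symmetric to that of $V$, so we consider $V$. On $X\otimes V=X\oplus(X\otimes V')$ write
\[
\Omega=\sum_{a,b}E_{ab}\otimes E_{ba}+\frac n2=\begin{pmatrix}\omega&\beta\\ \gamma&\Omega'\end{pmatrix}.
\]
Put $P(u)=\prod_i(u-\lambda_i)$ and $P'(u)=\prod_j(u-\lambda_j'+\frac12)$. For the moment, regard their coefficients as elements of $\mathfrak Z(\fg)$ and $\mathfrak Z(\fg')$. Then
\begin{equation}\label{eq:char}
P(\Omega)=0,\qquad P'(\Omega')=0,\qquad u-\omega-\beta(u-\Omega')^{-1}\gamma=P(u)/P'(u).
\end{equation}
In the first identity $\mathfrak Z(\fg)$ acts on $X$, and in the second $\mathfrak Z(\fg')$ acts diagonally on $X\otimes V'$. These two are the characteristic identities of \cite{Gr}. They may be checked on finite-dimensional modules, where $\Omega$ is $\lambda_i$ on the summand $\lambda+e_i$, and $\Omega'$ is $\lambda_j'-\frac12$ on the summand $\lambda'$ coming from $\lambda'-e_j$.

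The third identity is between series in $u^{-1}$ with coefficients in $U(\fg)^{\fg'}$, and this algebra is $\mathfrak Z(\fg)\otimes\mathfrak Z(\fg')$ by \cite{Kn}. So it suffices to check it on a Zariski dense set of pairs $(\lambda,\lambda')$. Take $X$ and $Y$ finite-dimensional and irreducible, with $\lambda$ and $\lambda'$ interlacing and all gaps at least $\frac32$. Apply $\Hom_{\fg'}(Y,\,\cdot\,)$. Then $\Omega$ and $\Omega'$ become matrices with characteristic polynomials $P$ and $P'$, and the identity is the formula for the determinant of a block matrix.

Now apply $\cF$. The polynomials $P$ and $P'$ become scalar polynomials. We write the argument for covariant $\cF$; in the other case $\beta$ and $\gamma$ exchange roles.

In (1), $\lambda_i$ is a simple root of $P$ and is not a root of $P'$. By \eqref{eq:char},
\[
\cF(\psi X)=\ker(\Omega-\lambda_i)=\{(v,(\lambda_i-\Omega')^{-1}\gamma v):v\in\cF(X)\}.
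\]
So $\cF(\eta^*)$ is bijective. The map $\cF(\eta^*\eta_0)$ is the residue of $P'/P$ at $\lambda_i$, a non-zero scalar.

In (2), $b=\lambda_j'-\frac12$ is a simple root of $P'$ and is not a root of $P$. Comparing Casimir eigenvalues shows that $\ker(\Omega'-b)$ is the summand of $\cF(X\otimes V')$ belonging to $\psi'Y$. Let $\pr_b$ be the projection onto it. The map $\beta$ is injective on this summand, since $b$ is not an eigenvalue of $\Omega$. Moreover $\beta\pr_b\gamma$ is minus the residue of $P/P'$ at $b$, a non-zero scalar. Hence $\beta$ on this summand and $\pr_b\gamma$ are both bijective.
\end{proof}

In particular, $\cE^*(\pi,\pi')$ depends up to isomorphism only on the signature $w$. We denote it by $\cE^*(w)$.

\subsection{Crossing a Fence}
\begin{proposition}\label{prop:cross}
Let $(\pi,\pi')$ be regular. Let $z$ be either (1) the largest entry of $\lambda'$, or (2) the largest entry of $\lambda$. Let $(\tilde\pi,\tilde\pi')$ be the pair obtained by raising $z$ by one. There is a long exact sequence
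\[
\cdots\to\cE^m(\tilde\pi,\tilde\pi')\to\cE^m(\pi,\pi')\to R^m\to\cE^{m+1}(\tilde\pi,\tilde\pi')\to\cdots .
\]
Here $R^m=0$ unless $z+\frac12$ is an entry of the other parameter and has the same sign as $z$. In that case the two entries form a tight turn $A$, and $R^m=\cE^{m+e(A)}(\pi_A,\pi_A')$. If $e(A)=0$, the map to $R^0$ is a non-zero multiple of $S\mapsto S_A$.
\end{proposition}

\begin{proof}[Proof in case (1)]
Take $f_1$ with the sign of $z$, and put $t=z-\frac{n-1}2$. Since $\fn=\fn'\oplus\C E_{10}$ is abelian, there is an exact triangle of complexes of $(\fg_1',K_1')$-modules
\begin{equation}\label{eq:tri}
C^*(\fn,\pi)_t\longrightarrow C^*(\fn',\pi)_t\xrightarrow{\ E_{10}\ }C^*(\fn',\pi)_{t+1}.
\end{equation}
Apply $\Ext^*_{\fg_1',K_1'}(\,\cdot\,,\pi_1')$. By \eqref{eq:F2}, the second and third terms give $\cE^*(\pi,\pi')$ and $\cE^*(\pi,\tilde\pi')$. By \eqref{eq:max}, the first term gives $R^*$.

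By naturality, \eqref{eq:F2} sends $S$ to the composite of $C^*(\fn',S)$ with a non-zero morphism $C^*(\fn',\pi')_t\to\pi_1'[-a'(z)]$. This morphism is an isomorphism in the derived category, by \eqref{eq:max}. The last assertion follows.
\end{proof}

\begin{proof}[Proof in case (2)]
Let $\epsilon$ be the sign of $z$. Suppose first that $\epsilon=+$ and $p=1$. Then $G'$ is compact, $\lambda'$ has no plus sign, and $\pi$ is an irreducible generalized Verma module whose restriction to $G'$ does not depend on $z$. So the assertion holds with $R^*=0$. In all other cases we may choose $f_1\in V'$ of sign $\epsilon$.

\emph{Step 1. Coinduction.} Let $I$ be the $K$-finite part of $\Hom_{\fg'}(U(\fg),\pi')$, and let $\ev\colon I\to\pi'$ be evaluation at $1$. Restriction from $(\fg,K)$ to $(\fg',K')$ is exact and preserves projectives. Hence $\ev$ identifies $\Ext^*_{\fg,K}(X,I)$ with $\Ext^*_{\fg',K'}(X,\pi')$.

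There is a unique $\fg$-map $V^*\otimes I\to I$ whose composite with $\ev$ is $v^*\otimes\phi\mapsto v^*(f_0)\ev\phi$. Let $\mu$ be its restriction to $f_1^*\otimes I$. The line $\C f_1^*$ is the character $\chi^{-1}$ of $\bar\fr$, and $\ev\circ\mu=0$. For an $(\bar\fr,M_1)$-module $X$ put
\[
C(X,I)=C^*(\bar\fr,M_1;\Hom(X,I)),\qquad C'(X)=C^*(\bar\fr',M_1';\Hom(X,\pi')).
\]
With $Z$ as in \eqref{eq:F1}, we obtain maps of complexes with zero composite:
\begin{equation}\label{eq:three}
C(Z\otimes\chi,I)\xrightarrow{\ \mu\ }C(Z,I)\xrightarrow{\ \ev\ }C'(Z).
\end{equation}

We claim that the total complex of \eqref{eq:three} is acyclic. This gives the long exact sequence. Indeed, by \eqref{eq:F1} the first two terms compute $\cE^*(\tilde\pi,\pi')$ and $\cE^*(\pi,\pi')$, shifted by $n-a(z)$. By \eqref{eq:max} for $\pi'$, the third term computes $R^*$ with the same shift.

The claim also gives the last assertion. By naturality, \eqref{eq:F1} sends a map $\pi\to I$ to its composite with a generator $c$ of
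\[
\Ext^{n-a(z)}_{\bar\fr,M_1}(Z,\pi)=\Hom(Z,H^{n-a(z)}(\bar\fn,\pi)).
\]
So the image of $S$ in $R^0$ is the restriction of $S\circ c$ to $\bar\fr'$, which is $S_A$.

\emph{Step 2. Completion.} Let $\fs$ be the span of the $E_{0b}$ and $E_{b0}$ with $f_b$ negative, so that $\fp=\fp'\oplus\fs$. To $\phi\in I$ attach the formal series in $X$
\[
\phi(k,X)=\ev\bigl(\exp(-X)k^{-1}\phi\bigr)\qquad(k\in K_\C,\ X\in\fs).
\]
Put $I_j=\Ind_{K'}^K(S^j(\fs)^*\otimes\pi')$, the algebraic induction. By the Poincar\'e--Birkhoff--Witt theorem, these series identify $I$ with $\bigoplus_{\kappa\in\widehat K}\prod_jI_j(\kappa)$ as a $K$-module. The map $\mu$ is multiplication by $f_1^*(k\exp(X)f_0)$. Elements of $\fg$ lower the order of vanishing in $X$ by at most one. So $\fg$ and $\mu$ act on the completion $\hat I=\prod_jI_j$.

The inclusion $C(Z,I)\to C(Z,\hat I)$ is a quasi-isomorphism, and likewise for $Z\otimes\chi$. To see this, filter by the number of arguments in $\fp$. This filtration is finite. The cohomology of each graded piece is a product of groups $\Ext^*_{\bar\fr\cap\fk,M_1}(\tau,\,\cdot\,)$ with $\tau$ finite-dimensional. Each such functor commutes with sums and products. By Kostant's theorem it vanishes on all but finitely many $K$-types, so it takes the same value on $I$ and on $\hat I$. We may therefore replace $I$ by $\hat I$ in \eqref{eq:three}.

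\emph{Step 3. Passage to the motion group.} Filter the first two complexes by the order of vanishing plus the number of arguments in $\fp$. If $\epsilon=-$, shift the filtration on the first complex by one. Filter the third complex by the number of arguments in $\fp'$. These decreasing filtrations are complete, and the maps respect them. So it suffices to prove the claim for the associated graded complexes.

Let $G_0=K_\C\ltimes\fp$, with $\fp$ regarded as a vector group. Let $Q_0\subset G_0$ be the connected subgroup with Lie algebra $\fq_0=(\bar\fr\cap\fk)\ltimes(\bar\fr\cap\fp)$. Define $G_0'$ and $Q_0'$ in the same way, and let $\fp'$ act trivially on $\pi'$.

In the graded differential, the brackets $[\fp,\fp]$ disappear, and so does the action of $\fp$ on $Z$ and on $\pi'$. Only the leading term of the action of $\fp$ on $\hat I$ remains, namely differentiation in $X$. Thus $\bigoplus_jI_j=\Ind_{G_0'}^{G_0}\pi'$, the space of regular sections of a bundle on the affine variety
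\[
G_0/G_0'=K_\C\times_{K'_\C}\fs=\{(v,v^*)\in V\times V^*:v^*(v^+)=1\}.
\]
Here $v=k(f_0+Xf_0)$, and $v^+$ is its component in $V^+$. The leading term of $\mu$ is multiplication by $f_1^*(v)$. It has degree $0$ in $X$ if $\epsilon=+$, and degree $1$ if $\epsilon=-$.

The equation $f_1^*(v)=0$ defines a smooth reduced hypersurface, which is the orbit $Q_0/Q_0'$ of the base point $(f_0,f_0^*)$. Indeed, $\bar\fr$ is the stabilizer of $\ker f_1^*$. The subgroup of $K_\C$ with Lie algebra $\bar\fr\cap\fk$ is transitive on the possible components of $(v,v^*)$ in $V^+\times(V^+)^*$. The vector group $\bar\fr\cap\fp$ is transitive on the fibre of the hypersurface over the base point. Hence there is an exact sequence of $Q_0$-modules
\[
0\to\chi^{-1}\otimes\Ind_{G_0'}^{G_0}\pi'\to\Ind_{G_0'}^{G_0}\pi'\to\Ind_{Q_0'}^{Q_0}\pi'\to0 .
\]

Decompose $Z$ into $M_1$-types $\tau$. Each graded piece is a product over $\tau$, so we may treat one $\tau$ at a time. It remains to see that restriction and evaluation give an isomorphism
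\[
H^*\bigl(\fq_0,M_1;\tau^*\otimes\Ind_{Q_0'}^{Q_0}\pi'\bigr)\xrightarrow{\ \sim\ }H^*(\fq_0',M_1';\tau^*\otimes\pi').
\]
The complexifications of $M_1$ and $M_1'$ are Levi factors of $Q_0$ and $Q_0'$. So the two sides are the rational cohomology groups of $Q_0$ and $Q_0'$ \cite{Ho}. Since $Q_0/Q_0'$ is affine, induction is exact, and the isomorphism is Shapiro's lemma \cite[I.4.6 and I.5.13]{Ja}.
\end{proof}

\subsection{The Branching Law for Harish-Chandra Modules}
\begin{lemma}\label{lem:vanish}
We have $\cE^*(w)=0$ in each of the following cases:
\begin{enumerate}
\item two adjacent letters of $w$ are equal;
\item $w$ begins with $\op$ or $-$;
\item $w$ begins with $+\oi$ or $\oi+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from a regular pair. In case (1), lower the first of the two letters until it meets the second. The translated representation is zero, and Lemma~\ref{lem:move} applies.

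Suppose that $w$ begins with $\op$, and use the notation of \eqref{eq:tri}. By \eqref{eq:max}, the maps $E_{10}\colon C^*(\fn',\pi)_{t+k}\to C^*(\fn',\pi)_{t+k+1}$ are quasi-isomorphisms for all $k\ge0$. But $E_{10}$ lies in $\fk$, so it acts locally nilpotently. Hence these complexes are acyclic, and \eqref{eq:F2} gives the vanishing.

For the remaining cases we make two remarks.

(a) Let $X_0\to X_1\to\cdots$ be uniformly bounded complexes with acyclic direct limit. If every map induces an isomorphism on $\Ext^*(\,\cdot\,,Y)$, then $\Ext^*(X_0,Y)=0$. This follows from the exact sequence $0\to\bigoplus X_k\to\bigoplus X_k\to\varinjlim X_k\to0$.

(b) Let $x$ be the largest entry of $\lambda$, of sign $\epsilon$, and let $\pi_k$ be obtained by raising it to $x+k$. If $f_b$ has sign $-\epsilon$, then the system $\eta_b\colon\pi_k\to\pi_{k+1}$ has direct limit zero. Indeed, $\eta_b$ commutes with $U(V^\epsilon)$. The first coordinate of the highest weight of any $U(V^\epsilon)$-type of $\pi_k$ is at least $k$ plus a constant.

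If $w$ begins with $-$, apply (a) and (b) to $\eta_0$, using Lemma~\ref{lem:move}.

Suppose that $w$ begins with $+\oi$, with entries $x$ and $y$. We may assume $x\ge y+\frac32$. Take $f_1$ negative, put $t=y-\frac{n-1}2$, and consider
\[
X_k=C^*(\fn',\pi_k)_{t+k},\qquad\eta_0E_{10}\colon X_k\to X_{k+1}.
\]
The map $E_{10}$ is a quasi-isomorphism by \eqref{eq:max} and \eqref{eq:tri}. The map $\eta_0$ induces an isomorphism on $\Ext^*(\,\cdot\,,\pi_1')$ by \eqref{eq:F2} and Lemma~\ref{lem:move}. By (a) and (b), it suffices to show that $\eta_0E_{10}$ induces a multiple of $\eta_1$ on cohomology.

Apply $\pr\circ\,\Omega=(x+k)\pr$ to $v\otimes f_1$. This gives
\[
\textstyle\sum_{b\ge0}\eta_bE_{1b}=(x+k-\frac n2)\eta_1 .
\]
Let $\iota_b$ be contraction with $E_{1b}$, and put $h=\sum_{b\ge2}\iota_b\otimes\eta_b$. Let $\partial$ be the differential. Since $[E_{1c},\eta_b]=\delta_{bc}\eta_1$, on cochains of degree $i$ we have
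\[
\textstyle\partial h+h\partial=\sum_{b\ge2}\eta_bE_{1b}+i\,\eta_1 .
\]
On the values of such a cochain in $X_k$, the element $E_{11}$ acts by $t+k+i$. Therefore $\eta_0E_{10}=(x-\frac n2-t)\eta_1-(\partial h+h\partial)$, as required.

Finally, Proposition~\ref{prop:cross} gives $\cE^*(\oi+\cdots)\simeq\cE^*(+\oi\cdots)$.
\end{proof}

\begin{theorem}\label{thm:ext}
The space $\cE^m(w)$ is a line if $m=0$ and $w$ is a GGP pattern, and is zero otherwise. If a regular pair has a GGP signature whose first turn $A$ is tight, then $S\mapsto S_A$ is bijective.
\end{theorem}

\begin{proof}
The case $n=0$ is trivial. For $n>0$ write $w=z_1\cdots z_r\,z\cdots$, where $z_1,\dots,z_r$ are of one kind and $z$ is of the other. We use induction on $n$, and then on $r$.

The words in Lemma~\ref{lem:vanish} are not GGP patterns. So we may assume that $z_1$ is $+$ or $\oi$, and that the signs of the $z_i$ alternate. Then $z_1,\dots,z_r$ obey the sign rule.

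Let $w^\flat$ be obtained by exchanging $z_r$ and $z$. We claim that $\cE^*(w^\flat)=0$. If $r=1$, this is Lemma~\ref{lem:vanish}. If $r\ge2$, then in $w^\flat$ the letter $z$ stands between two letters of the other kind which have opposite signs. So $w^\flat$ is not a GGP pattern, and the claim follows by induction on $r$.

Choose a regular pair for which the turn $A=z_rz$ is tight. The entry $z$ is the largest in its parameter, and raising it gives $w^\flat$. Hence $\cE^m(w)\simeq R^m$ in Proposition~\ref{prop:cross}.

If $z$ and $z_r$ have opposite signs, then $w$ is not a GGP pattern and $R^*=0$. If they have the same sign, then $e(A)=0$ by Lemma~\ref{lem:degree}, and $\cE^m(w)\simeq\cE^m(\pi_A,\pi_A')$. Moreover, $w$ is a GGP pattern exactly when the signature of $(\pi_A,\pi_A')$ is. Induction on $n$ completes the proof.
\end{proof}

\section{$(\fq,L)$-cohomologies and GGP Pairs}

We shall use the following compatibility. Let $X$ be a $(\fg,H)$-module with infinitesimal character $\lambda$, and let $c\in\Ext^m_{\fg,H}(X,\pi)$. For a move of $\lambda$, the class $c\otimes1$ respects the primary decompositions. Denote its relevant component by $\psi c$. Since $v\mapsto v\otimes f_0$ and $v\mapsto v\otimes f_0^*$ are natural,
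\begin{equation}\label{eq:natural}
\eta_0\circ c=\psi c\circ\eta_0\quad\text{in }\Ext^m_{\fg',H'}(X,\psi\pi).
\end{equation}

\subsection{Non-Vanishing at a Turn}
Call a turn \emph{proper} if it is a peak of level $\ge0$ or a valley of level $<0$. The first turn of a signature is proper. Distinct proper turns are disjoint, since overlapping turns are a peak and a valley of the same level.

\begin{proposition}\label{prop:turn}
Let $(\pi,\pi')$ be regular, let $S\ne0$, and let $A$ be a tight proper turn. Then $S_A\ne0$.
\end{proposition}

\begin{proof}
We first show that the assertion is invariant under a move, between regular pairs, of an entry of $\lambda$ outside $A$. Put
\[
Z=\chi^t\boxtimes\pi_A,\qquad X=U(\fg)\otimes_{U(\fr_A)}Z,\qquad X'=U(\fg')\otimes_{U(\fr_A')}Z,
\]
and let $\iota\colon X'\to X$ be the natural map. Let $a$ be the degree of $Z$ in $H^*(\fn_A,\pi)$, and let $c$ generate the line $\Ext^a_{\fg,M_1}(X,\pi)$. Then $S_A$ is the class
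\[
S\circ c\circ\iota\in\Ext^a_{\fg',M_1'}(X',\pi')=\Hom_{\fg_1'}(\pi_A,\pi_A').
\]

Use tildes for the moved pair. The tensor identity gives $\psi X=\tilde X$. The map $\eta_0\colon X\to\tilde X$ commutes with $E_{11}$. So it sends the extreme eigenspace $Z$ into $\tilde Z$, and $\eta_0\circ\iota$ factors through $\tilde\iota$. By Lemma~\ref{lem:move} we may write $S=\tilde S\circ\eta_0$. Then \eqref{eq:natural} gives
\[
S\circ c\circ\iota=\tilde S\circ\psi c\circ\eta_0\circ\iota .
\]
Thus $S_A\ne0$ implies $\tilde S_A\ne0$. The reverse move gives the converse, because the operators are unique up to scalars.

Now use induction on $n$. Let $B$ be the first turn. If $A=B$, apply Theorem~\ref{thm:ext}. Otherwise $A$ and $B$ are disjoint, and we make $B$ tight by moving its entry of $\lambda$. Then $S_B\ne0$ by Theorem~\ref{thm:ext}, and $(S_B)_A\ne0$ by induction. By Lemma~\ref{lem:commute}, $(S_A)_B\ne0$. Hence $S_A\ne0$.
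\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Theorem~\ref{thm:ext}, the signature is a GGP pattern and $S$ is unique up to a scalar. Consider the statement
\begin{quote}
$(\ast)$\quad $\Hom_{\fg'}(N',N)$ is a line, and $S\circ c\circ\cD\ne0$ for some $\cD$ in it and some $c\in\Ext^d_{\fg,L}(N,\pi)$.
\end{quote}
This is (1) and (2). Part (3) then follows from Proposition~\ref{prop:kostant}.

\emph{Step 1. Moves of $\lambda$ and lowering moves of $\lambda'$ preserve $(\ast)$.} The data $\fq$, $L$ and $d$ depend only on the signature. By the tensor identity, $\psi N$ and $\psi'N'$ are the modules attached to the moved parameters. So the dimension of $\Hom_{\fg'}(N',N)$ is unchanged, by Lemma~\ref{lem:move}.

For a move of $\lambda$, write $S=\tilde S\circ\eta_0$. By \eqref{eq:natural},
\[
\tilde S\circ\psi c\circ(\eta_0\circ\cD)=S\circ c\circ\cD\ne0 .
\]

For a lowering move of $\lambda'$, Lemma~\ref{lem:move} gives a map $\tilde S\colon\pi\to\psi'\pi'\subset\pi'\otimes V'^*$ such that $S$ is the contraction of $(\tilde S\otimes1)\circ\gamma$. Let $\cD^\sharp\colon N'\otimes V'^*\to N$ be adjoint to $\gamma\circ\cD$. The map $\gamma$ is natural on $\fg$-modules, so $\gamma\circ c=(c\otimes1)\circ\gamma$. Hence $S\circ c\circ\cD$ is the partial trace over $V'$ of
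\[
\tilde S\circ c\circ\cD^\sharp\in\Ext^d_{\fg',L'}(N'\otimes V'^*,\pi'\otimes V'^*).
\]
This class is therefore non-zero. It takes values in $\psi'\pi'$, so by Wigner's lemma its restriction to $\psi'N'$ is non-zero. This is $(\ast)$ for the moved pair.

It thus suffices to prove $(\ast)$ for one regular pair of each signature. We use induction on $n$.

\emph{Step 2. One level.} If only the level $0$ occurs, then $G=L$ is compact, $N=\pi$, $N'=\pi'$ and $d=0$. The statement $(\ast)$ is Weyl's branching law.

\emph{Step 3. Removal of an extreme level.} Otherwise, let $k\ne0$ be the highest or the lowest level. The letters of level $k$ form $n_k$ proper turns, which are peaks if $k>0$ and valleys if $k<0$. Choose a regular pair for which they are all tight.

Apply Lemma~\ref{lem:commute}(1) with $U=V_k$. We obtain $\fu_1$, $\tau$, $\pi_1$, $\pi_1'$, $S_1$ and a common degree $a$. By Proposition~\ref{prop:turn}, used $n_k$ times, $S_1\ne0$.

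Let $\fq_1=\fl_1\oplus\fu_1\supset\fq$ be the corresponding parabolic subalgebra. Let $N_1$, $N_1'$ and $d_1$ be attached to the pair $(\pi_1,\pi_1')$ on $V_k^\perp$. Then
\[
N=U(\fg)\otimes_{U(\fq_1)}(\tau\boxtimes N_1),\qquad N'=U(\fg')\otimes_{U(\fq_1')}(\tau\boxtimes N_1'),
\]
and $d=a+d_1$.

The identity element of $\mathfrak{gl}(V_k)$ has the same extreme eigenvalue on $N$ and on $N'$. The eigenspaces are $\tau\boxtimes N_1$ and $\tau\boxtimes N_1'$. So every $\cD\colon N'\to N$ is induced from a unique $\cD_1\colon N_1'\to N_1$, and conversely. By induction, $\Hom_{\fg'}(N',N)$ is a line.

Finally, consider the spectral sequence
\[
\Ext^i_{\fl_1,L}\bigl(\tau\boxtimes N_1,H^j(\fu_1,\pi)\bigr)\Longrightarrow\Ext^{i+j}_{\fg,L}(N,\pi).
\]
By Wigner's lemma only the summand $\tau\boxtimes\pi_1$ contributes, and it lies in the row $j=a$. Since $U(V_k)\subset L$, we get
\[
\Ext^{d}(N,\pi)=\Ext^{d_1}(N_1,\pi_1),\qquad\text{and likewise}\qquad\Ext^{d}(N',\pi')=\Ext^{d_1}(N_1',\pi_1').
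\]
By naturality, the map $c\mapsto S\circ c\circ\cD$ becomes $c_1\mapsto S_1\circ c_1\circ\cD_1$. This is non-zero by induction. \qed

\subsection{The Number of Levels Is Optimal}
Let $V=\tilde V_{-s}\oplus\dots\oplus\tilde V_r$ be any decomposition into definite subspaces spanned by basis vectors, with $f_0\in\tilde V_0$. Define $\tilde L$ and $\tilde\fq$ as in Section~\ref{ss:domain}. For a finite-dimensional $(\tilde\fq,\tilde L)$-module $E$, put $N(E)=U(\fg)\otimes_{U(\tilde\fq)}E$. Any restriction map on $H^*(\tilde\fq,\tilde L;\pi\otimes E^\vee)$ that is induced by $S$, together with a map of coefficients or a differential operator, factors through
\begin{equation}\label{eq:univ}
\Ext^*_{\fg,\tilde L}(N(E),\pi)\to\Ext^*_{\fg',\tilde L'}(N(E),\pi'),\qquad c\mapsto S\circ c .
\end{equation}

\begin{theorem}\label{thm:optimal}
If \eqref{eq:univ} is non-zero for some $E$, then all levels of the signature lie in $[-s,r]$. In particular, for $\tilde\fq=\fP$ and $S\ne0$, the map \eqref{eq:univ} is non-zero for some $E$ if and only if the signature is coherent.
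\end{theorem}

\begin{proof}
We may replace $N(E)$ by its $\lambda$-primary component. This has a finite filtration with quotients $N(E_\zeta)$, where $E_\zeta$ is irreducible with parameter $\zeta-\rho(\tilde\fu)$ and $\zeta$ is a permutation of $\lambda$.

By the Poincar\'e--Birkhoff--Witt theorem, $N(E_\zeta)$ has an exhaustive increasing filtration by $\fg'$-modules whose quotients are generalized Verma modules (compare \cite{Ko}). They are induced from the $\tilde L'$-types of
\[
E_\zeta\otimes S\Bigl(\bigoplus_{k>0}\tilde V_k^*\oplus\bigoplus_{k<0}\tilde V_k\Bigr).
\]
Write the parameter of such a type as $\zeta'-\rho(\tilde\fu')$. By the rules of Weyl and Pieri, the entries of $\zeta$ and $\zeta'$ alternate in each block $k$. The largest of them belongs to $\zeta$ if $k\ge0$, and to $\zeta'$ if $k<0$. So each block contributes $0$ or $1$ to the height if $k\ge0$, and $0$ or $-1$ if $k<0$. Hence the path of $(\zeta,\zeta')$ stays between the heights $-s$ and $r+1$.

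Suppose that some level of $(\lambda,\lambda')$ lies outside $[-s,r]$. Then no $\zeta'$ is a permutation of $\lambda'$. By Wigner's lemma, all $\Ext$ groups from the quotients to $\pi'$ vanish. The cochain complex for $N(E_\zeta)$ is then an inverse limit of acyclic complexes along surjections, so it is acyclic. Thus \eqref{eq:univ} is zero.

For $\fP$ we have $r=0$ and $s\le1$. The converse for $\fP$ is Theorem~\ref{thm:main}.
\end{proof}

\subsection{Coherent Pairs}
We recall the content of \cite[Conjecture 6.3]{HKS}. Let $(\pi,\pi')$ be a coherent pair of discrete series, with operator $S$. A coherent pair $(\sigma,\sigma')$ is \emph{elementary} if the minimal $K'$-type of $\sigma'$ occurs in the minimal $K$-type of $\sigma$. The conjecture asks for an elementary pair $(\sigma,\sigma')$ with operator $T$, and irreducible finite-dimensional representations $F$ and $F'$ with $\Hom_G(\pi\otimes F,\sigma)\ne0$. It also asks for non-zero maps
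\[
\pr_F\colon F\to F',\qquad\mathsf A\colon\sigma\to\pi\otimes F,\qquad\mathsf A'\colon\sigma'\to\pi'\otimes F'
\]
with $(S\otimes\pr_F)\mathsf A=\mathsf A'T$. All arrows in the square
\[
\begin{CD}
H^d(\fP,K;\sigma\otimes W_\sigma^\vee)@>>>H^d(\fP',K';\sigma'\otimes W_{\sigma'}^\vee)\\
@V\mathsf A_*VV@VV\mathsf A'_*V\\
H^d(\fP,K;\pi\otimes F\otimes W_\sigma^\vee)@>>>H^d(\fP',K';\pi'\otimes F'\otimes W_{\sigma'}^\vee)
\end{CD}
\]
should be isomorphisms. So should the comparison maps between the bottom row and the cohomology of $\pi\otimes W_\pi^\vee$ and $\pi'\otimes W_{\pi'}^\vee$.

\begin{cor}\label{cor:HKS}
The conjecture holds for every coherent pair, with $\sigma'=\pi'$, with $F'$ trivial, and with $F$ a symmetric power of $V$.
\end{cor}

\begin{proof}
Raise the negative entries of $\lambda$ until all valleys of level $-1$ are tight. Say that this takes $\ell$ moves and gives $\sigma$. Then $W_{\pi'}$ occurs in $W_\sigma$, by Weyl's law. The highest weights of the minimal types are obtained from those of $W_\sigma$ and $W_{\pi'}$ by adding the same sum of noncompact roots \cite[Section 2.5]{HKS}. This sum is dominant, so the interlacing persists and $(\sigma,\pi')$ is elementary. The top arrow is an isomorphism by Theorem~\ref{thm:main}, with $\cD$ of order zero.

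Put $F=S^\ell V$ and $\pr_F=(f_0^*)^{\ell}$. Let $\mathsf A$ be the composite $\sigma\subset\pi\otimes V^{\otimes\ell}\to\pi\otimes F$, and let $\mathsf A'$ be the identity. Then
\[
T:=(S\otimes\pr_F)\mathsf A=S\circ\eta^*\circ\dots\circ\eta^*
\]
is non-zero by Lemma~\ref{lem:move}. By the same lemma, the projection $\pi\otimes V^{\otimes\ell}\to\sigma$ is non-zero on $\pi\otimes f_0^{\otimes\ell}$. Hence $\Hom_G(\pi\otimes F,\sigma)\ne0$.

By Pieri's rule, $W_\sigma$ occurs exactly once in $W_\pi\otimes F$. The comparison map for $G$ is therefore an isomorphism \cite[Proposition 6.11]{HKS}, and the one for $G'$ is the identity. So the four spaces in the square are lines. The top and right arrows are isomorphisms, and the square commutes. Hence the other two arrows are isomorphisms as well.
\end{proof}

\part{Global applications and examples}

\section{Restriction of Dolbeault Cohomology}

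Let $\Gamma\subset G$ be a torsion-free cocompact lattice such that $\Gamma'=\Gamma\cap G'$ is cocompact in $G'$. Suppose that $\pi$ and $\pi'$ have a GGP signature and are realized in $C^\infty(\Gamma\backslash G)$ and $C^\infty(\Gamma'\backslash G')$. The operator $\cD$ descends to the quotients, and induces
\begin{equation}\label{eq:global}
H^d(\Gamma\backslash D,\cW^\vee)\longrightarrow H^d(\Gamma'\backslash D',\cW'^\vee).
\end{equation}
The two sides are the $(\fq,L)$- and $(\fq',L')$-cohomology of the spaces of smooth functions. By the Matsushima-type decomposition \cite[Section 3]{Ca}, they contain the two sides of \eqref{eq:main} as direct summands.

\begin{cor}\label{cor:global}
The period $(f,f')\mapsto\int_{\Gamma'\backslash G'}f\,\overline{f'}$ is non-zero on $\pi\times\pi'$ if and only if the $(\pi,\pi')$-component of \eqref{eq:global} is non-zero.
\end{cor}

\begin{proof}
Let $S$ be restriction to $\Gamma'\backslash G'$ followed by the orthogonal projection to $\pi'$. Then $S$ lies in $\Hom_{\fg',K'}(\pi,\pi')$, and it is non-zero exactly when the period is.

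The complexes $C^*(\fg,L;\Hom(N,C^\infty))$ form a resolution of $\mathcal O(\cW^\vee)$ which computes its cohomology, and similarly on $\Gamma'\backslash D'$. Restriction of cochains, composed with $\cD$, lifts the differential operator to these resolutions. So the component in question is the map \eqref{eq:main} for $S$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Interleaving Patterns in Examples}\label{sec:ex}

\subsection{The Pair $U(2,1)\downarrow U(1,1)$}
The six GGP patterns are numbered as in \cite[Section 10]{HKS}.
\[
\begin{array}{c|c|c|c|c}
\text{Case}&\text{signature}&\text{levels}&D&d\\ \hline
\mathrm{I}&+\op+-\oi&0,0,0,1,1&\text{conjugate ball}&0\\
\mathrm{II}&+\op\oi-+&0,0,-1,-1,0&\text{ball}&1\\
\mathrm{III}&+-+\op\oi&0,1,2,2,1&\text{non-classical}&1\\
\mathrm{IV}&+-\oi\op+&0,1,1,0,0&\text{conjugate ball}&1\\
\mathrm{V}&\oi\op+-+&-1,-2,-2,-1,0&\text{non-classical}&1\\
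\mathrm{VI}&\oi-+\op+&-1,-1,0,0,0&\text{ball}&0
\end{array}
\]
Cases II and VI are the coherent ones. Cases I and IV are detected on the ball with the conjugate complex structure. By Theorem~\ref{thm:optimal}, neither complex structure detects Cases III and V. They are detected on the three-dimensional non-classical domain $U(2,1)/U(1)^3$ of \cite{Ca}.

\subsection{Totally Degenerate Limits}
Let $p-q$ be $0$ or $1$. Let all entries of $\lambda$ equal $x$, with signs $+,-,+,\dots$. Let all entries of $\lambda'$ equal $x-\frac12$, with alternating signs ending in minus. The path rises $n+1$ times and then falls $n$ times, and the signature is a GGP pattern.

Here $L$ is the diagonal torus, $\fu$ is the nilradical of a Borel subalgebra, and $d=\binom p2+\binom q2$. The character $W$ restricts to $W'$, so $\cD$ has order zero. By Theorems~\ref{thm:ext} and~\ref{thm:main}, there is an operator $S$, unique up to a scalar, and the ordinary restriction map
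\[
H^d(\fu,\pi)\longrightarrow H^d(\fu',\pi')
\]
is non-zero. For $n=2$ this is the analogue for unitary groups of the map in \cite[Theorem 1.3]{Le}. Corollary~\ref{cor:global} identifies the global question \cite[Question 1.4]{Le}, for the components belonging to these representations, with the non-vanishing of the GGP period.

\end{document}
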